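\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{HMW}{Hamiltonian Milnor--Wood problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}

\title{Unbounded Euler classes for flat Hamiltonian bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that flat Hamiltonian bundles with closed fiber need not satisfy a Milnor--Wood inequality. Every closed symplectic manifold of dimension at least $4$ has a blow-up which is the fiber of flat Hamiltonian bundles over the $2$-torus with arbitrarily large characteristic numbers. For the Hamiltonian loops obtained by moving the center of a small blow-up around a sphere, we determine exactly when such an inequality holds.
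\end{abstract}

\setcounter{section}{1}
\bigskip

Let $M$ be a closed, connected symplectic manifold and $\Ham(M)$ its group of Hamiltonian diffeomorphisms. Bundles with structure group $\Ham(M)$ over a closed oriented surface $\Sigma$ are classified by $\pi_1\Ham(M)$. We write $P_\gamma(\Sigma)$ for the bundle corresponding to $\gamma$, and call it \emph{flat} if it comes from a homomorphism $\pi_1(\Sigma)\to\Ham(M)$. Each homomorphism $\chi\colon\pi_1\Ham(M)\to\R$ defines a characteristic class, with value $\chi(\gamma)$ on $P_\gamma(\Sigma)$. Its pullback $e_\chi\in H^2(\Ham(M);\R)$ to the cohomology of the discrete group will be called an \emph{Euler class}. If $e_\chi$ is \emph{bounded}, that is, represented by a bounded cocycle, then its values on flat bundles are at most linear in the genus of the base. The model for such a bound is the inequality of Milnor and Wood for circle bundles \cite{Milnor,Wood}.

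\begin{HMW}
Are the Euler classes of $\Ham(M)$ bounded for every closed symplectic manifold $M$?
\end{HMW}

Several results point towards a positive answer. Entov \cite{Entov} bounded commutator lengths in the universal cover of $\Ham(M)$ from below using quantum cohomology. Ostrover \cite{Ostrover} found Calabi quasimorphisms which are nonzero on $\pi_1\Ham(M)$, and Shelukhin \cite{Shelukhin} showed that one natural homomorphism $\chi$ extends to a quasimorphism for every $M$. Kawasaki and Maruyama \cite{KM} characterized boundedness in terms of such extensions, and used this to obstruct flat structures on certain Hamiltonian bundles. To our knowledge, no unbounded Euler class of $\Ham(M)$ has been found for closed $M$.

For groups of homeomorphisms there are many unbounded classes. Examples were given by Calegari for the plane \cite{Calegari}, by Mann for Seifert fibered $3$-manifolds \cite{Mann}, by Monod and Nariman for $S^3$ \cite{MN}, and by Fournier-Facio, Monod and Nariman for Euclidean spaces and spheres \cite{FMN}. A finite invariant measure changes the picture: it forces the real Euler class of a flat sphere bundle to vanish \cite{HT}. See \cite{Maruyama} for recent results of the same kind.

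We answer the problem in the negative. Since $\pi_1\Ham(M)$ is finite when $M$ is a surface, the following covers every dimension in which this is possible.

\begin{thm}\label{unbounded thm}
Every closed, connected symplectic manifold of dimension at least $4$ has a blow-up $M$ at three points such that $\Ham(M)$ has an unbounded Euler class. This class is nonzero on a subgroup $\Z^2\subset\Ham(M)$.
\end{thm}

We deduce this from a more precise statement. Let $(X,\omega)$ be closed and connected, of dimension $2n\geq4$, and let $M_r$ be its blow-up in a ball of radius $r$ centered at a point $p$. Moving $p$ around a class $A\in\pi_2(X,p)$ gives, for small $r$, an element $\gamma_A\in\pi_1\Ham(M_r)$. These loops were studied by K\c{e}dra \cite{Kedra} and McDuff \cite{McDuff}; we recall their definition in Section \ref{loops sec}.

\begin{thm}\label{dichotomy thm}
Let $A\in\pi_2(X,p)$. The following holds for all sufficiently small $r>0$.
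\begin{enumerate}
\item[(a)] If $\omega(A)=c_1(A)=0$, then there are two commuting elements of $\Ham(M_r)$ whose lifts to the universal cover have commutator $\gamma_A$. The bundle $P_{k\gamma_A}(T^2)$ is flat for every $k\in\Z$.
\item[(b)] Otherwise, there is a constant $C$ such that $|k|\leq Ch$ whenever $P_{k\gamma_A}(\Sigma)$ is flat and $\Sigma$ has genus $h$.
\end{enumerate}
\end{thm}

The loop $\gamma_A$ has infinite order as soon as $A$ is nonzero in $H_2(X;\R)$ (Lemma \ref{order lem}). It can even come from a circle action.

\begin{cor}\label{circle cor}
Give the factors of $S^2\times S^2$ equal areas, and let the circle rotate them in opposite directions. Let $M$ be a sufficiently small equivariant blow-up at a fixed point where the weights are $(1,-1)$. The circle action has infinite order in $\pi_1\Ham(M)$, and the $M$-bundle associated to any principal circle bundle over $T^2$ of even Euler number is flat.
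\end{cor}

The two maps in Theorem \ref{dichotomy thm}(a) come from Hamiltonian diffeomorphisms of $X$ with disjoint supports. One turns a thin neighborhood of a circle through $p$ once along itself. The other drags this neighborhood around $A$ and returns it to its place, which is where the two hypotheses are used. Varying the amplitude of a cut-off rotation while keeping its partner in a commutator fixed is a device of Mann \cite{Mann}, and commuting twists give the planar examples in \cite{Calegari}. Here the two maps define a trivial $X$-bundle, and the characteristic number appears only after blowing up.

\medskip
Section \ref{prelim sec} reviews flat bundles and computes the characteristic numbers of the loops $\gamma_A$. The commuting maps are constructed in Section \ref{proof sec}.

\paragraph{Quasimorphisms and Hofer's norm.}
Part (b) of Theorem \ref{dichotomy thm} rests on the theorem of Shelukhin mentioned above. For $\gamma\in\pi_1\Ham(M)$ with $\dim M=2n$, put
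$$I(\gamma)=\int_{P_\gamma(S^2)}c_1^{V}u^n.$$
Here $c_1^V$ is the first Chern class of the vertical tangent bundle, and $u$ is the coupling class: the unique class that restricts to the symplectic class on the fiber and satisfies $u^{n+1}=0$.

\begin{thm}[Shelukhin \cite{Shelukhin}]\label{shelukhin thm}
For every closed symplectic manifold $M$, the universal cover of $\Ham(M)$ has a homogeneous quasimorphism whose restriction to $\pi_1\Ham(M)$ is $I$.
\end{thm}

By contrast, the loops in part (a) do not grow in any conjugation-invariant norm. In particular, their asymptotic Hofer norm, in the sense of Polterovich \cite{Polterovich}, is zero.

\begin{cor}\label{hofer cor}
Suppose that $\omega(A)=c_1(A)=0$, that $A\neq0$ in $H_2(X;\R)$, and that $r$ is small. Then $\gamma_A$ generates an infinite cyclic group which is bounded in Hofer's pseudonorm, and on which every homogeneous quasimorphism of the universal cover of $\Ham(M_r)$ vanishes.
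\end{cor}

\section{Preliminaries}\label{prelim sec}

We refer to \cite{MS} for blow-ups, Moser's argument and the neighborhood theorem for isotropic submanifolds. Families of diffeomorphisms are smooth, and concatenations are reparametrized so as to remain smooth.

Let $G$ be a Hamiltonian diffeomorphism group. Its universal cover is a central extension
$$0\to\pi_1G\to\widetilde G\to G\to1,$$
and $e_\chi$ is the image under $\chi$ of the class of this extension. Let $\rho\colon\pi_1(\Sigma)\to G$ be a homomorphism, where $\Sigma$ has genus $h$, and lift the images of the standard generators to $\tilde a_i,\tilde b_i\in\widetilde G$. As in \cite{Milnor}, with the appropriate sign convention, the flat bundle defined by $\rho$ is $P_\gamma(\Sigma)$, where
\begin{equation}\label{milnor eq}
\gamma=\prod_{i=1}^h[\tilde a_i,\tilde b_i],\qquad\text{and}\qquad\langle\rho^*e_\chi,[\Sigma]\rangle=\chi(\gamma).
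\end{equation}
Thus $P_\gamma(\Sigma)$ is flat if and only if $\gamma$ is a product of $h$ commutators in $\widetilde G$.

\paragraph{Commuting pairs.}
Suppose $f,g\in G$ commute, and let $\gamma=[\tilde g,\tilde f]$. Since $\gamma$ is central,
\begin{equation}\label{power eq}
[\tilde g,\tilde f^k]=k\gamma\qquad\text{for all }k\in\Z.
\end{equation}
If $z$ is a cocycle representing $e_\chi$, then \eqref{milnor eq} gives $|z(g,f^k)-z(f^k,g)|=|k\chi(\gamma)|$. So $e_\chi$ is unbounded whenever $\chi(\gamma)\neq0$.

To compute $\gamma$, choose a path $f_s$ from $\id$ to $f$. Then $gf_sg^{-1}$ is a path with the same endpoints, and $\gamma$ is the class of the loop that goes out along $gf_sg^{-1}$ and back along $f_s$.

\subsection{Hamiltonian loops on a blow-up}\label{loops sec}

From now on $G=\Ham(X)$, and $G_p$ is the stabilizer of $p$. Evaluation at $p$ is a fiber bundle $G\to X$ with smooth local sections and fiber $G_p$. Let
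$$\partial\colon\pi_2(X,p)\to\pi_1(G_p)$$
be its connecting homomorphism.

Fix a Darboux chart centered at $p$, and let $B(\rho)\subset\C^n$ be the ball of radius $\rho$ in this chart. We say that $\phi\in G_p$ is \emph{unitary on $B(\rho)$} if it agrees there with an element of $U(n)$. For $r<\rho$, such a map lifts to a symplectomorphism $\hat\phi$ of $M_r$, and lifting respects composition. A path of such maps starting at the identity lifts to a Hamiltonian isotopy. Indeed, the closed $1$-forms generating the lifted path are exact off the exceptional divisor, which has codimension $2$, so they are exact.

The following linearization lemma is standard.

\begin{lem}\label{linear lem}
Let $\phi_z$ be a family in $G_p$ parametrized by an interval or a square $Z$. Suppose that the $\phi_z$ with $z\in\partial Z$ are unitary on a common ball. Then the family is homotopic in $G_p$, relative to $\partial Z$, to one whose members are all unitary on a common ball.
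\end{lem}

\begin{proof}
Write $d\phi_z(0)=U_zS_z$, with $U_z$ unitary and $S_z$ positive definite and symplectic. The maps $x\mapsto t^{-1}\phi_z(tx)$, with $t$ going from $1$ to $0$, followed by the maps $U_zS_z^t$, with $t$ going from $1$ to $0$, form a path $\kappa_{z,\tau}$ of symplectic germs fixing $0$. It runs from $\phi_z$ to $U_z$, and is constant for $z\in\partial Z$.

The isotopies $\phi_z^{-1}\kappa_{z,\tau}$ are generated by Hamiltonians that vanish at $0$. By compactness, these are defined on a common small ball, on which they vanish identically for $z\in\partial Z$. Multiply them by a fixed cut-off function supported in this ball and equal to $1$ near $0$. The resulting Hamiltonian isotopies $\Theta_{z,\tau}$ of $X$ agree with $\phi_z^{-1}\kappa_{z,\tau}$ on a common smaller ball. The required homotopy is $\phi_z\Theta_{z,\tau}$.
\end{proof}

By the lemma, $\partial A$ is represented by a loop $\ell$ of maps that are unitary on some $B(\rho)$. For $r<\rho$, we define $\gamma_A\in\pi_1\Ham(M_r)$ to be the class of $\hat\ell$. Applying the lemma to a homotopy shows that two choices of $\ell$ give the same class for all sufficiently small $r$.

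We now describe $\hat P=P_{\gamma_A}(S^2)$. Since $\ell$ is contractible in $G$, the $X$-bundle over $S^2$ that it defines can be identified with $X\times S^2$. The fixed point $p$ gives a section $\sigma$. We choose the sign convention for $\partial$ so that the projection of $\sigma$ to $X$ represents $A$. The normal bundle $N$ of $\sigma$ then has degree $c_1(A)$, and $\hat P$ is the blow-up of $X\times S^2$ along $\sigma$.

Let $\eta\in H^2(\hat P;\R)$ be minus the Poincar\'e dual of the exceptional divisor $\mathbb P(N)$, and let $F$ be the pullback of the positive generator of $H^2(S^2)$. We regard classes in $H^2(X;\R)$ as classes on $\hat P$ by pullback. On $\mathbb P(N)$, the class $\eta$ is the first Chern class of $\mathcal O(1)$, so it satisfies $\eta^n+c_1(N)\eta^{n-1}=0$ there. For $v,v_i\in H^2(X;\R)$, this gives
\begin{equation}\label{numbers eq}
\begin{gathered}
\int_{\hat P}\eta^{n+1}=c_1(A),\qquad\int_{\hat P}\eta^nv=-v(A),\\
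\int_{\hat P}\eta^jv_1\cdots v_{n+1-j}=0\quad\text{for }0\leq j\leq n-1.
\end{gathered}
\end{equation}
In the last line, the case $j=0$ holds because $\dim X=2n$. The other cases hold because $v_1v_2$ vanishes on $\sigma$. On the fiber, $\int_{M_r}\eta^n=-1$ and $\eta v=0$. Consequently, for $\lambda,m\in\R$,
\begin{equation}\label{top eq}
\int_{\hat P}(v+\lambda\eta+mF)^{n+1}
=\lambda^{n+1}c_1(A)-(n+1)\lambda^nv(A)+(n+1)\,m\Big(\int_Xv^n-\lambda^n\Big).
\end{equation}

The nontriviality of loops of this kind goes back to \cite{Kedra,McDuff}. We include a short proof of the version we need.

\begin{lem}\label{order lem}
If $A\neq0$ in $H_2(X;\R)$, then $\gamma_A$ has infinite order, even in $\pi_1\Homeo(M_r)$.
\end{lem}

\begin{proof}
The powers of $\ell$ are unitary on the same ball as $\ell$, and represent the classes $\partial(kA)$. So it is enough to show that $\hat P$ is topologically nontrivial.

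Suppose it is trivial. Each class $v+\lambda\eta$ on the fiber then extends to $\hat P$ by pullback under a projection $\hat P\to M_r$. This extension has the form $v+\lambda\eta+m(v,\lambda)F$, with $m$ linear, and its $(n+1)$st power is zero. By \eqref{top eq}, the polynomial $m(v,\lambda)\big(\int_Xv^n-\lambda^n\big)$ is divisible by $\lambda^n$. The second factor is not divisible by $\lambda$, since $\int_X\omega^n\neq0$. As $n\geq2$, it follows that $m=0$. Now \eqref{top eq} gives $v(A)=0$ for every $v$, a contradiction.
\end{proof}

\begin{lem}\label{I lem}
If $\omega(A)$ and $c_1(A)$ are not both zero, then $I(\gamma_A)\neq0$ for all sufficiently small $r>0$.
\end{lem}

\begin{proof}
Put $s=\pi r^2$, $a=\omega(A)$, $b=c_1(A)$, $V=\int_X\omega^n$ and $K=\int_Xc_1\omega^{n-1}$. The symplectic class of $M_r$ is $[\omega]+s\eta$, and $c_1^V=c_1(X)+(n-1)\eta$. By \eqref{top eq}, the coupling class is
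$$u=[\omega]+s\eta+mF,\qquad m=\frac{s^n}{V-s^n}\Big(a-\frac{sb}{n+1}\Big).$$
Expanding $c_1^Vu^n$ and using \eqref{numbers eq}, we find
$$I(\gamma_A)=-n(n-1)s^{n-1}a+(n-2)s^nb+n\,m\big(K-(n-1)s^{n-1}\big).$$
If $a\neq0$, the first term dominates as $s\to0$. If $a=0$, $b\neq0$ and $n\geq3$, the second does. If $a=0$, $b\neq0$ and $n=2$, then
$$I(\gamma_A)=-\frac{2b\,s^3(K-s)}{3(V-s^2)},$$
which is nonzero for small $s>0$, whatever the value of $K$.
\end{proof}

\section{Proof of Theorems \ref{unbounded thm} and \ref{dichotomy thm}}\label{proof sec}

Part (b) of Theorem \ref{dichotomy thm} is now immediate. Let $D$ be the defect of the quasimorphism in Theorem \ref{shelukhin thm}. On a product of $h$ commutators, it has absolute value at most $2hD$. So if $P_{k\gamma_A}(\Sigma)$ is flat, then $|k|\,|I(\gamma_A)|\leq2hD$, and Lemma \ref{I lem} gives the bound.

For part (a), we look for commuting elements $f,g$ of the identity component of $G_p$, both trivial near $p$, whose commutator in the universal cover of that component is $\partial A$. We begin with $g$.

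\begin{defi}\label{sweep def}
Let $c\colon\R/\Z\to X$ be a contractible loop with $c(0)=p$, and let $g_t$ be a path in $G_p$ with $g_0=\id$ and $g_1\circ c=c$. Then $t\mapsto g_t\circ c$ is a closed path in the based loop space $\Omega X$. We say that $g_t$ \emph{sweeps $c$ around $A$} if this closed path represents $A$ under the canonical isomorphism $\pi_1(\Omega X,c)\cong\pi_2(X,p)$.
\end{defi}

The next two lemmas are an elementary, one-dimensional instance of Gromov's flexibility of subcritical isotropic submanifolds \cite{Gromov}. Each uses one of the two hypotheses on $A$.

\begin{lem}\label{area lem}
If $\omega(A)=0$, then there are an embedded contractible circle $c$ with $c(0)=p$ and a path in $G_p$ that sweeps $c$ around $A$.
\end{lem}

\begin{proof}
Start with any embedded contractible circle through $p$, and an arc $J$ of it with $p$ in its interior. The loops that agree with this circle on $J$ form a space homotopy equivalent to $\Omega X$. So we can represent $A$ by a family of such loops $c_t$, equal to the given circle for $t$ near $0$ and $1$. Double points in this family depend on three parameters and critical points on two. Since $\dim X\geq4$, we may assume by general position that every $c_t$ is embedded.

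Let $a(t)$ be the symplectic area swept out between times $0$ and $t$. Then $a(0)=0$ and $a(1)=\omega(A)=0$. We modify the family so that the swept area is zero at all times.

By compactness, there is a Darboux ball $W$, centered at an interior point of $J$ and not containing $p$, that meets each $c_t$ only in $J$. We may take coordinates $x_i,y_i$ on $W$ in which $J$ is the $x_1$-axis. Choose functions $\alpha,\beta$ of $x_1$, supported near $0$, with $\int\alpha\beta'\,dx_1=1$. By making them oscillate rapidly, we can take both to be as $C^0$-small as we wish. Replace the part of $c_t$ in $W$ by the graph
$$x_2=\alpha(x_1),\qquad y_2=\pm\,a(t)\,\beta(x_1),$$
with the remaining coordinates zero. If $\alpha$ and $\beta$ are small enough, these graphs stay in $W$. The new circles, still called $c_t$, are embedded, satisfy $c_0=c_1$, and represent $A$. By Stokes' theorem, the graphs sweep out area $\pm a(t)$ up to time $t$. With the right choice of sign, the total swept area is identically zero.

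It follows that, for each $t$, the covector field $\omega(\partial_tc_t,\cdot)$ along $c_t$ pulls back to an exact $1$-form on $\R/\Z$. Extend a primitive to a tubular neighborhood of $c_t$, with the prescribed derivatives in the normal directions, and cut it off. This gives functions $H_t$ on $X$, smooth in $t$, with $dH_t=\omega(\partial_tc_t,\cdot)$ at every point of $c_t$. Their Hamiltonian flow $g_t$ satisfies $g_t\circ c_0=c_t$, and in particular fixes $p$. Take $c=c_0$.
\end{proof}

The symplectic normal bundle of a circle is trivial. By the isotropic neighborhood theorem, $c$ therefore has a neighborhood with coordinates
$$(\theta,w)\in\R/\Z\times\R^{2n-1},\qquad w=(y,\zeta)\in\R\times\C^{n-1},$$
in which $c(\theta)=(\theta,0)$ and $\omega=d\theta\wedge dy+\omega_{\C^{n-1}}$.

\begin{lem}\label{chern lem}
If moreover $c_1(A)=0$, then the path in Lemma \ref{area lem} can be chosen so that its endpoint is the identity on a neighborhood of $c$.
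\end{lem}

\begin{proof}
Let $g_t$ be the path given by Lemma \ref{area lem}. In the coordinates above, $L(\theta)=dg_1(\theta,0)$ is a loop in the stabilizer $Q\subset\Sp(2n,\R)$ of the vector $\partial_\theta$. Pull back $TX$ by the map of the torus $(t,\theta)\mapsto g_t(c(\theta))$. The derivatives $dg_t$ trivialize this bundle over the cylinder $[0,1]\times\R/\Z$, with clutching function $L$. Hence the class of $L$ in $\pi_1\Sp(2n,\R)=\Z$ is $\pm c_1(A)=0$.

The quotient $\Sp(2n,\R)/Q=\R^{2n}\setminus\{0\}$ is $2$-connected, because $n\geq2$. So $Q$ is connected and $\pi_1Q\to\pi_1\Sp(2n,\R)$ is an isomorphism. Choose loops $L_\tau$ in $Q$ with $L_0\equiv\id$ and $L_1=L$.

Consider the germs along $c$ given by
$$(\theta,w)\longmapsto(\theta,0)+L_\tau(\theta)(0,w).$$
The last of these has the same $1$-jet along $c$ as $g_1$, so we may continue by linear interpolation to $g_1$. We obtain a path $\psi_\tau$ of germs of diffeomorphisms from $\id$ to $g_1$. Each fixes $c$ pointwise and has symplectic derivative along $c$.

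Thus $\psi_\tau^*\omega-\omega$ vanishes at the points of $c$. Apply Moser's argument, using the primitive of this form given by radial contraction in $w$. It produces germs $\mu_\tau$, smooth in $\tau$ and fixing $c$ pointwise, such that $\psi_\tau\mu_\tau$ is symplectic. At the two endpoints the primitive is zero, so $\mu_\tau=\id$ there.

The closed $1$-forms generating $\psi_\tau\mu_\tau$ vanish along $c$, and so are exact near $c$. Cutting off their primitives gives a Hamiltonian isotopy $k_\tau$ of $X$ that fixes $c$ pointwise, with $k_1=g_1$ near $c$. The path $g_t$ followed by $k_\tau^{-1}g_1$ still sweeps $c$ around $A$, and its endpoint is the identity near $c$.
\end{proof}

We can now prove Theorem \ref{dichotomy thm}(a). Let $g_t$ be the path given by Lemma \ref{chern lem}, and put $g=g_1$. Let $U$ be a coordinate neighborhood of $c$ on which $g=\id$. Choose a cut-off function $\xi(w)$, equal to $1$ near $w=0$, such that the Hamiltonian $y\,\xi(w)$ is supported in $U$. Let $f_s$ be its flow, and put $f=f_1$. Near $c$ this flow is $(\theta,w)\mapsto(\theta+s,w)$. Therefore
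$$f_s(p)=c(s),\qquad f=\id\text{ near }c,\qquad gf_sg^{-1}=f_s\text{ for all }s.$$

The path $f_s$ moves $p$, so it does not lift to the blow-up, and we replace it by one that does. Choose a based null-homotopy $d_\lambda$ of $c$, with $d_0=c$ and $d_1\equiv p$. Lifting it through the bundle $G\to X$ gives paths $f^\lambda_s$ from $\id$ to $f$ with
$$f^0_s=f_s,\qquad f^\lambda_s(p)=d_\lambda(s).$$
In particular, $f^1_s$ is a path in $G_p$. Let $\ell$ be the loop in $G_p$ that goes out along $gf^1_sg^{-1}$ and back along $f^1_s$.

We claim that $\ell$ represents $\pm\partial A$. The two families $f^\lambda_s$ and $gf^\lambda_sg^{-1}$ agree at $\lambda=0$, so together they form a disc in $G$ bounded by $\ell$. Evaluating this disc at $p$ gives the closed path in $\Omega X$ made of the two paths $d_\lambda$ and $g\circ d_\lambda$. Now consider the square
$$(t,\lambda)\longmapsto g_t\circ d_\lambda\in\Omega X.$$
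Its sides are these two paths, a constant path, and the closed path $g_t\circ c$, which represents $A$. So the evaluated disc represents $\pm A$, and the claim follows from the definition of $\partial$.

Since $f$ and $g$ are the identity near $p$, Lemma \ref{linear lem} lets us deform the paths $f^1_s$ and $g_t$ in $G_p$, relative to their endpoints, until they are unitary on a common ball. The loop $\ell$ keeps its homotopy class and becomes unitary on a ball as well. For small $r$, the lifted paths show that $\hat f$ and $\hat g$ belong to $\Ham(M_r)$. They commute, because $f$ and $g$ do. By the description of commuting pairs in Section \ref{prelim sec}, the commutator of their lifts to the universal cover is
$$[\hat\ell]=\pm\gamma_A.$$
Replacing $\hat f$ by its inverse if necessary, we obtain $\gamma_A$. By \eqref{milnor eq} and \eqref{power eq}, the pair $(\hat g,\hat f^k)$ is the holonomy of a flat structure on $P_{k\gamma_A}(T^2)$. This proves Theorem \ref{dichotomy thm}.
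\qed

\begin{proof}[Proof of Theorem \ref{unbounded thm}]
Let $X$ be the blow-up of the given manifold in two disjoint balls of the same radius. Lines in the two exceptional divisors have the same area and the same Chern number, and they are linearly independent in homology. Their difference $A$ is therefore a spherical class, nonzero in $H_2(X;\R)$, with $\omega(A)=c_1(A)=0$.

Take $M=M_r$ with $r$ small. By Lemma \ref{order lem}, $\gamma_A$ has infinite order. Since $\R$ is divisible, there is a homomorphism $\chi\colon\pi_1\Ham(M)\to\R$ with $\chi(\gamma_A)=1$. By Theorem \ref{dichotomy thm}(a), the class $e_\chi$ is unbounded and has nonzero pullback under a homomorphism $\Z^2\to\Ham(M)$. This homomorphism is injective, since proper quotients of $\Z^2$ have no real cohomology in degree $2$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{circle cor} and \ref{hofer cor}]
For Corollary \ref{circle cor}, take $A=[S^2\times\mathrm{pt}]-[\mathrm{pt}\times S^2]$ and an equivariant Darboux chart at the fixed point. Then $\omega(A)=c_1(A)=0$. The connecting homomorphism of $\SO(2)\to\SO(3)\to S^2$ sends a generator to twice a generator. So $\pm\gamma_A$ is the circle action traversed twice, and Lemma \ref{order lem} and Theorem \ref{dichotomy thm}(a) apply.

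For Corollary \ref{hofer cor}, let $\tilde f,\tilde g$ be lifts of the commuting pair in $\Ham(M_r)$. By \eqref{power eq}, every $k\gamma_A$ is the product of $\tilde g$ and a conjugate of $\tilde g^{-1}$. Its Hofer pseudonorm is thus at most twice that of $\tilde g$. For the same reason, a homogeneous quasimorphism is bounded on the multiples of $\gamma_A$, and so vanishes on them.
\end{proof}

\begin{rem}
The argument gives no estimate for the admissible radii $r$, and Theorem \ref{dichotomy thm} concerns only the loops $\gamma_A$, which need not generate $\pi_1\Ham(M_r)$. In particular, we do not determine whether Corollary \ref{circle cor} remains true for the monotone blow-up of $S^2\times S^2$.
\end{rem}

\end{document}
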